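\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\up}{\uparrow}
\newcommand{\down}{\downarrow}
\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dC}{d_{\mathcal C}}
\newcommand{\lC}{\ell_{\mathcal C}}

\begin{document}

\title{Volume bounds genus times distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a bridge surface for a hyperbolic link, or a Heegaard surface for a closed hyperbolic 3-manifold, and let $d$ be its distance in the curve complex. We prove that $|\chi(T)|(d-2)$ is at most a universal constant times the hyperbolic volume. In particular, once the distance is at least 3, bridge number and genus are bounded linearly by volume. The same method bounds $|\chi(T)|$ times the curve complex translation length of a pseudo-Anosov map of $T$ by a universal multiple of the volume of its mapping torus. The dependence on genus and on distance is optimal up to the constant.
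\end{abstract}
\maketitle

\section{Introduction}

Blair, Campisi, Johnson, Taylor, and Tomova \cite{BCJTT1,BCJTT2} discovered that a bridge surface $T$ of distance $\dC(T)\geq 3$ cannot have large bridge number $b(T)$ unless the knot has large genus. One expects bridge number and distance to be visible in the geometry of the knot complement as well. For a surface of fixed topological type, curve complex distance has often been used to bound volume from below, but the constants in such estimates deteriorate as the surface grows. We show that the best constant in fact \emph{increases} linearly with the size of the surface. Our main applications are the following.

\begin{theorem}\label{apps1}
There is a universal constant $C$ for which the following hold.
\begin{enumerate}
\item If $T$ is a bridge sphere with $b(T)\geq3$ for a hyperbolic link $K\subset S^3$, then
\[ b(T)\,(\dC(T)-2)\leq C\vol(S^3-K). \]
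Moreover, every diagram of $K$ has at least $b(T)(\dC(T)-2)/C$ twist regions.
\item If $T$ is a Heegaard surface of genus $g$ for a closed, orientable hyperbolic 3-manifold $M$, then
\[ g\,(\dC(T)-2)\leq C\vol(M). \]
\item Let $\phi$ be an orientation preserving pseudo-Anosov map of a surface $T$ other than a one-holed torus or four-holed sphere. If $M_\phi$ is its mapping torus and $\lC(\phi)$ is its stable translation length in the curve complex, then
\[ |\chi(T)|\,\lC(\phi)\leq C\vol(M_\phi). \]
\end{enumerate}
\end{theorem}

Conclusion (1) is a geometric counterpart of the theorem of \cite{BCJTT1}. Some hypothesis on distance is needed, since there are hyperbolic knots of bounded volume and unbounded bridge number \cite{PZ}. The inequality says nothing about knots of distance at most 2, which is where any counterexample to the cabling conjecture would lie \cite{BCJTT2,Gr}.

Conclusion (2) assumes nothing about injectivity radius, and $T$ need not have minimal genus. Schleimer \cite{Sc} proved that in a fixed closed 3-manifold the splittings of distance at least 3 have bounded genus, with a bound at least exponential in the size of a triangulation. Our bound is linear in the size of a triangulation, and even in the volume. The threshold 3 cannot be lowered, because Casson and Gordon found hyperbolic manifolds having splittings of distance at least 2 and arbitrarily large genus (see \cite{MSS}).

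Conclusions (2) and (3) have the best possible form. A closed surface of genus $g$ contains a filling pair of curves meeting $O(g)$ times, and a product $\phi$ of large powers of the two Dehn twists has $\lC(\phi)\geq1$ \cite{AT}. Drilling the two curves out of $M_\phi$ leaves a manifold that can be triangulated with $O(g)$ tetrahedra, so $\vol(M_\phi)=O(g)$. Gluing two handlebodies by the $k$-th power of a suitable conjugate of $\phi$ gives, for large $k$, a splitting of distance at least $k/2$ \cite{AS} in a manifold of volume $O(gk)$.

\section{Background and Previous Results}\label{background}

We write $\eta(\cdot)$ for a regular neighborhood. All constants implied by $O(\cdot)$ are universal. There are two settings. In the \defn{bridge case}, $X$ is the exterior of a link, possibly empty, in a closed, connected, orientable 3-manifold, and $T$ is the part in $X$ of a Heegaard surface that cuts the link into trivial arcs. The sides of $T$ are the \defn{lower} side $X_\down$ and the \defn{upper} side $X_\up$. In the \defn{fibered case}, $X$ is the mapping torus of an orientation preserving homeomorphism $\phi$ of a compact, connected, orientable surface $T$.

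We always assume that $X$ is irreducible and $\partial$-irreducible, that $\pi_1X$ is nonabelian, and that $T$ is neither a sphere with at most four holes nor a torus with at most one. Put
\[ n=|\chi(T)|\geq2. \]
The map $\pi_1T\to\pi_1X$ is surjective or injective, so its image is nonabelian. No curve parallel to $\partial T$ bounds a disc in $X$.

A simple closed curve in $T$ is \defn{essential} if it cuts off neither a disc nor a collar of a boundary component. The \defn{curve complex} $\mc C(T)$ records isotopy classes of essential curves, with disjoint curves at distance at most 1. Curves meeting $i$ times are at distance at most $2i+1$ \cite[Lemma 2.1]{MM}. In the bridge case, let $\mc D_\down$ and $\mc D_\up$ be the sets of essential curves that bound discs in $X_\down$ and $X_\up$. Their members are \defn{compressing curves}, and $\dC(T)$ is the distance between the two sets. In the fibered case there are no compressing curves, and $\lC(\phi)=\lim_k d(c,\phi^kc)/k$ for any essential curve $c$.

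A \defn{skeleton} for $X$ is a finite connected simplicial 2-complex $\Sigma$ in the interior of $X$ such that $\Sigma$ is a union of triangles, $\pi_1\Sigma\to\pi_1X$ is onto, and every component of $X-\eta(\Sigma)$ has abelian fundamental group. These components are the \defn{pieces}. Let $\Gamma$ be the 1-skeleton of $\Sigma$. Since $\Gamma$ is connected and does not lie in a ball, $X-\Gamma$ is irreducible.

A \defn{copy} of $T$ is a co-oriented surface $F$ that is properly isotopic to $T$ and transverse to $\Sigma$. We use isotopies to identify copies with $T$. The \defn{graph} of $F$ is $G(F)=F\cap\Sigma$ and its \defn{weight} is $|F\cap\Gamma|$. The copy is \defn{normal} if it meets each triangle only in arcs joining distinct sides. Disjoint normal copies cut the triangles into discs, called \defn{polygons}. An arc of $\Gamma$ between consecutive intersection points is a \defn{segment} if it contains no vertex of $\Gamma$. A polygon between two parallel normal arcs is a \defn{rectangle}, and the other polygons are \defn{bad}. The observation behind Kneser's finiteness theorem is:
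\begin{equation}\label{kneser}
\parbox{0.85\textwidth}{Each triangle contains at most four bad polygons. In total, at most three of their sides are segments.}
\end{equation}

We also need to measure subsets of $T$. For a connected graph or subsurface $Y\subset T$, let $\widehat Y$ be the union of $\eta(Y)$ with its complementary discs, and define the \defn{area} of $Y$ to be $\rho(Y)=\max(0,-\chi(\widehat Y))$. For disconnected $Y$, sum over the components. Call $Y$ \defn{large} if $\eta(Y)$ contains an essential curve. A \defn{frontier curve} of $Y$ is a component of the frontier of $\eta(Y)$. Cutting $T$ along the frontier curves that do not bound discs gives the following elementary facts, which we use freely.
\begin{enumerate}
\item[(a)] Area is monotone under inclusion, and $\rho(Y)+\rho(T-\eta(Y))=n$.
\item[(b)] Attaching an arc to $Y$ raises its area by at most 1.
\item[(c)] If $\rho(Y)\geq1$, then $Y$ is large. If $Y$ is large and $\rho(Y)<n$, then $Y$ has an essential frontier curve. If $Y$ is not large, it lies in a union of disjoint discs and boundary collars.
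\item[(d)] For connected $Y$, the area and the isotopy classes of the essential frontier curves depend only on the conjugacy class of the image of $\pi_1Y$. The area is zero exactly when this image is cyclic.
\end{enumerate}

Distance was introduced by Hempel \cite{He}. It is bounded above in terms of the Euler characteristic of an essential surface \cite{Ha,BS} or of a second splitting \cite{ST}. In \cite{BCJTT1,BCJTT2}, bridge number enters such bounds through a count showing that most intersections of $T$ with a surface of non-meridional boundary slope never change during a sweepout. We look for the same kind of persistence in the intersections of $T$ with a skeleton.

On the geometric side, Brock \cite{Br} compared the volume of a mapping torus with translation length in the pants graph, with constants depending on the fiber. Effective lower bounds for volume in terms of arc or curve complex distance are due to Futer and Schleimer \cite{FS}, whose constant has order $|\chi(T)|^{-4}$, and to Aougab, Taylor, and Webb \cite{ATW}. Lackenby and Purcell \cite{LP} compared the triangulation complexity of a mapping torus with translation length in the mapping class group, again with constants depending on the fiber. We know of no earlier general estimate of this kind whose constant grows with $|\chi(T)|$.

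Our proof borrows several ideas. Crossing a manifold by normalizing between consecutive normal surfaces, while treating parallelity bundles as single objects, is the strategy of \cite{LP}. Finding disjoint curves through the parallelity bundles on both sides of a splitting is the strategy of \cite{Sc}. Lemma \ref{flows} is a version of the almost normal surface theory of Rubinstein and Stocking \cite{St}, argued in the spirit of \cite{Ba}, and one-sided normalization is the barrier argument of \cite{JR}. The uniformity in $T$ comes from Lemma \ref{marks} and from Steps 2 and 3 of the proof of the Main Theorem.

\section{Theorems and Proofs}

We will deduce Theorem \ref{apps1} from the following statement.

\begin{corollary}\label{apps2}
There is a universal constant $C$ such that, if the interior of $X$ is hyperbolic of finite volume, then $n(\dC(T)-2)\leq C\vol(X)$ in the bridge case and $n\,\lC(\phi)\leq C\vol(X)$ in the fibered case.
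\end{corollary}

Hyperbolic geometry is used only to supply a small skeleton. The underlying result is topological.

\begin{theorem}[Main Theorem]\label{main}
Suppose that $X$ has a skeleton with $N$ triangles. In the bridge case, if $\dC(T)\geq3$, then
\[ n\leq18N+2\qquad\text{and}\qquad n\,\dC(T)=O(N). \]
In the fibered case, $n\,\lC(\phi)=O(N)$.
\end{theorem}

Fix such a skeleton $\Sigma$, and in the bridge case assume that $\dC(T)\geq3$. The proof requires some definitions and six lemmas.

Let $F$ be a copy. A \defn{reducing disc} for $F$ is a disc $D$, with interior disjoint from $F\cup\Gamma$, of one of two kinds. An \defn{edge disc} has boundary $s\cup e$, where $s$ is a segment and $e\subset F$ is an arc with interior disjoint from $\Gamma$. Pushing $F$ across it gives a copy $F/D$. A disc of the second kind is bounded by a curve in $F-\Gamma$ that bounds no disc in $F-\Gamma$. If that curve is essential in $F$, then $D$ is \defn{terminal}. If not, it bounds a disc in $F$, and replacing this disc by $D$ gives a surface $F/D$, which is a copy because $X$ is irreducible. In both cases the \defn{reduction} $F/D$ has smaller weight than $F$.

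\begin{lemma}\label{graph}
The graph $G$ of any copy $F$ is large. If $\rho(G)<n$, some compressing curve is disjoint from $G$. The same holds for $G\cup e$, if $s\cup e$ bounds an edge disc $D$ with $D\cap\Sigma=s$.
\end{lemma}

\begin{proof}
Each component of $F_0=F-\eta(\Sigma)$ lies in a piece. Hence none carries $\pi_1F$, and $G$ is large. If $\rho(G)<n$, some component of $F_0$ has nonabelian fundamental group, so $F_0$ has a compressing disc $E$ in a piece. We are done if $\partial E$ is essential in $F$. Otherwise $\partial E$ bounds a disc in $F$ containing some components of $G$. Replace that disc by $E$ and use induction on the number of components of $G$. The compressing curve obtained can be pushed off $E$, so it misses all of $G$.

For the last statement, extend $D$ slightly through $F$ and add it to $\Sigma$. This does not change the homeomorphism types of the pieces, so the same proof applies.
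\end{proof}

A connected union $Z$ of segments and rectangles on one side of $F$, with all segments having both ends on $F$, is an $I$-bundle over a graph. We call $Z$ a \defn{bundle} on $F$, with \defn{horizontal boundary} $P=Z\cap F$. Its neighborhood on that side is an $I$-bundle over a compact surface $B$. The frontier of this neighborhood consists of annuli, and $\eta(P)\to B$ is the orientation double cover.

\begin{lemma}\label{bundle}
Let $Z$ be a bundle on $F$ with horizontal boundary $P$.
\begin{enumerate}
\item If the inclusion $P\to F$ extends to a map $Z\to F$, then $\rho(P)=0$. This applies whenever $Z$ lies in a product $F\times I$.
\item Suppose that $\rho(P)\geq1$ and that an edge disc $D$, on the same side as $Z$, meets $Z$ exactly in its segment. Then $P$ has an essential frontier curve, and this curve is within distance $5$ of a compressing curve for that side.
\end{enumerate}
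\end{lemma}

\begin{proof}
(1) If $B$ is orientable, the two components of $P$ are disjoint and homotopic in $F$. A subsurface of positive area cannot be homotoped off itself, so $\rho(P)=0$. If $B$ is nonorientable, $\pi_1B$ is generated by simple one-sided loops $\gamma$. The preimage of such a loop is a simple closed curve in $F$ homotopic to the square of the image of $\gamma$. Since $F$ is orientable, that image is trivial. Thus $\pi_1P$ has trivial image.

(2) Write $\partial D=s\cup e$. Present $B$ as a disc with bands, the disc containing the point under $s$. Each band gives an arc of $B$ with both ends near the place where $D$ leaves $\eta(Z)$. The rectangle over this arc, together with two parallel copies of $D-\eta(Z)$, is an embedded disc. Its boundary lies in $F$ and crosses each frontier curve of $P$ at most twice. Up to homotopy, $Z\cup D$ is obtained from $P\cup e$ by attaching these discs. If all their boundaries were null-homotopic in $F$, then (1) would give $\rho(P)=0$. So one of them is a compressing curve, and it remains to find an essential frontier curve.

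If there is none, some component of $P$ carries $\pi_1F$. If $P$ is connected, each complementary region of $\eta(P)$ is a disc or a collar and meets only one frontier curve. But $e-\eta(P)$ joins the two boundary curves of a frontier annulus of $\eta(Z)$, a contradiction. If $P$ is disconnected, its other component has cyclic image in $\pi_1F$. The two components are homotopic in $X$, so $\pi_1F$ has cyclic image in $\pi_1X$, again a contradiction.
\end{proof}

\begin{lemma}\label{annuli}
Let $U$ be a product $F\times I$ or, in the bridge case, a side of the copy $F$. Let $\mc A$ be a union of disjoint annuli properly embedded in $U$, with boundary in the interior of $F$.
\begin{enumerate}
\item If $U$ is a product, then $\pi_1U$ is carried by a connected surface that is disjoint from $\mc A$ and consists of a subsurface of $F$ of positive area together with parallel copies of annuli of $\mc A$ having essential boundary.
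\item If $U$ is a side of $F$, there are a component $\Omega$ of $U-\mc A$ and a compressing curve for $U$ that misses every positive area component of $F-\partial\mc A$ not contained in $\Omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mc A_0$ consist of the annuli with essential boundary that are parallel into $F$. Let $\mc A_1$ consist of the remaining annuli that have at least one essential boundary curve. Given a component $H$ of $F-\partial\mc A_1$ of positive area, remove from it the discs and collars cut off by inessential curves of $\partial\mc A$. Then push it across the parallelisms of the outermost annuli of $\mc A_0$. The result is connected and disjoint from $\mc A$. Hence all positive area components of $H-\partial\mc A$ lie in one component of $U-\mc A$. In a product, $\mc A_1$ is empty, and (1) follows.

For (2), we are done if some curve of $\partial\mc A$ is a compressing curve for $U$. Otherwise $\mc A_1$ is incompressible. Choose a compressing disc meeting $\mc A_1$ minimally. The usual surgeries show that every intersection is a spanning arc of an annulus. An outermost such arc in the disc would $\partial$-compress an annulus of $\mc A_1$ to a disc disjoint from $\mc A_1$. That disc would have essential boundary, since the annulus is not parallel into $F$. So some compressing curve lies in a component $H$ of $F-\partial\mc A_1$, and the previous paragraph provides $\Omega$. (If $\rho(H)=0$, any $\Omega$ will do.)
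\end{proof}

Two disjoint normal copies are \defn{parallel} if they cobound a product in which every polygon is a rectangle.

\begin{lemma}\label{parallel}
If $F$ and $F'$ are parallel, then deleting some components of area zero from $G(F)$ and $G(F')$ leaves two homotopic embeddings in $T$ of the same graph, and these are large.
\end{lemma}

\begin{proof}
Each component of the part of $\Sigma$ between $F$ and $F'$ is a bundle on $F$, a bundle on $F'$, or a product running from $F$ to $F'$. The first two kinds have horizontal boundary of area zero, by Lemma \ref{bundle}(1). Those of the third kind give a homotopy between graphs $V\subset F$ and $V'\subset F'$.

Suppose that $V$ is not large. Apply Lemma \ref{annuli}(1) to the frontier annuli of the bundles on $F$, and remove from the resulting surface discs and collars containing $V$. What remains is connected, carries $\pi_1T$, and does not cross the frontier of $\eta(\Sigma)$. It contains a part of $F$ of positive area, so it does not lie in the neighborhood of a bundle. It therefore lies in a piece, which is impossible.
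\end{proof}

The next lemma converts changes in a graph into distance. An \defn{ordered graph} is a finite graph $Y\subset T$ with a total order on its edges. An \defn{initial subgraph} is the union of the edges in an initial interval. A \defn{mark} of $Y$ is an essential frontier curve of an initial subgraph. The marks of $Y$ are pairwise disjoint up to isotopy. If $Y$ is large, it has a mark, because its first large initial subgraph has area at most 1. A \defn{step} is one of the following operations:
\begin{itemize}
\item inserting or deleting one edge;
\item inserting or deleting a union of components of area zero;
\item subdividing edges, or replacing the embedding by a homotopic one.
\end{itemize}
Old edges keep their relative order, the parts of a subdivided edge take its place, and new edges may be put anywhere in the order.

\begin{lemma}\label{marks}
Let $Y_0,\dots,Y_k$ be large ordered graphs, each obtained from the last by a step. Suppose that $\rho(Y_i)\geq\lfloor n/2\rfloor$ for $0<i<k$. Then the marks of $Y_0$ and $Y_k$ are at distance $O(1+k/n)$.
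\end{lemma}

\begin{proof}
We first check that one step moves the marks a bounded distance. Steps of the second and third kinds preserve at least one mark. Suppose that an edge $e$ is inserted in $Y$. Let $S\cup f$ be the first large initial subgraph of $Y$, with $f$ its last edge. If $e$ comes after $f$, this subgraph is still initial. Suppose that $e$ comes before $f$. If $S\cup e$ is not large, then $S\cup e\cup f$ has area at most 1, and it gives a mark disjoint from that given by $S\cup f$. If $S\cup e$ is large, shrink to points the discs and collars filled by $S$. This shows that frontier curves of $S\cup e$ and $S\cup f$ meet at most four times.

This proves the lemma for $n\leq3$. For $n\geq4$, put $h=\lfloor n/2\rfloor$. It is enough to show that at most $h-1$ steps, starting from a graph of area at least $h$, move the marks a bounded distance. Choose an initial subgraph $S$ of area exactly $h$ and follow it through the steps, adding a new edge to it whenever that edge precedes one of its own. We arrive at an initial subgraph $S'$ with $\rho(S')\leq2h-1<n$. The part of $S$ that is never deleted has area at least 1. An essential curve in its neighborhood is disjoint, up to isotopy, from the frontier curves of both $S$ and $S'$. Both have essential frontier curves, so we have found marks at distance at most 2.
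\end{proof}

We now construct a way to move $T$ across $X$. Choose normal copies $F_1,\dots,F_m$ that are levels, from lower to upper, of a product $T\times I$, with no two consecutive ones parallel and with $m$ as large as possible. In the fibered case, we first cut $X$ along a normal copy, obtained by minimizing weight and removing circles, and we require $F_1$ and $F_m$ to be the two resulting boundary surfaces. In the bridge case we allow $m=0$ for the moment. The $F_i$ cut $X$ into \defn{regions}. Each product region contains a bad polygon, so by \eqref{kneser} the maximum exists and there are at most $4N+2$ regions.

A \defn{copy in a region} $R$ is one isotopic in $R$ to a push-off of an adjacent $F_i$. If $m=0$, it is any copy. By maximality, a normal copy in $R$ is parallel to exactly one of the surfaces $F_i$ bounding $R$. \defn{Label} it $\down$ if that surface is below it and $\up$ if that surface is above it. Label a terminal disc in $R$ by the side on which it lies.

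A \defn{flow} in $R$ starts with a normal copy $F$ in $R$ and a reducing disc $D\subset R$ that is disjoint from $\Sigma$, except along its segment if it is an edge disc. If $D$ is terminal, the flow ends at $D$. If $D$ is any other disc of the second kind, the flow ends at the normal copy $F/D$.

Suppose that $D$ is an edge disc with boundary $s\cup e$. Let $U$ be the part of $R$ on the side of $F$ containing $D$, and let $Z$ be the largest bundle containing $s$. Choose a maximal tree in the base graph of $Z$, and push $F$ across $D$ and across the part of $Z$ over this tree. This is a sequence of reductions along edge discs, and we call it a \defn{collapse}. It removes all segments of $Z$ from $U$. Each polygon of $U$ loses only collars of some of its sides, so it remains a disc. In particular, every circle of intersection with a triangle bounds a polygon. If some such circle is essential, the flow ends at the corresponding terminal disc. Otherwise we remove the circles by disc replacements, which delete balls from $U$. Every rectangle that survives has been left untouched.

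If the copy is now normal, the flow ends there. If not, an outermost arc with both ends on one side of a triangle cuts off an edge disc. This disc lies in $U$. Indeed, every component of the part of a triangle outside $U$ meets two sides of that triangle: this is true at the start, and it remains true as $U$ shrinks. We collapse along this edge disc and continue. Weight decreases, so the flow ends. Throughout a flow we keep calling the remnants of bad polygons bad, and we form bundles only from the original rectangles.

\begin{lemma}\label{flows}
Every region contains a flow whose start and end have different labels. In particular, $m\geq1$.
\end{lemma}

\begin{proof}
Suppose that $R$ contains no such flow. All copies and discs in this proof lie in $R$. Call two copies \defn{equivalent} if they are isotopic through surfaces transverse to $\Gamma$. Equivalent normal copies have the same pattern of normal arcs, and so the same label. By induction on weight, we will give every equivalence class a label $\lambda$ such that
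\begin{enumerate}
\item[(i)] $\lambda(F)$ is the label already defined, if $F$ is normal;
\item[(ii)] $\lambda(F)$ is the label of every terminal disc for $F$;
\item[(iii)] $\lambda(F)=\lambda(F/D)$ for every other reducing disc $D$.
\end{enumerate}
Suppose that this has been done for weights less than that of $F$. Each reducing disc $D$ for $F$ then has a label $\lambda(D)$, namely its own label if it is terminal and $\lambda(F/D)$ otherwise.

We claim that $\lambda(D)=\lambda(D')$ if $D\cap F$ and $D'\cap F$ are disjoint away from $\Gamma$. Since $X-\Gamma$ is irreducible, we may take the discs themselves to be disjoint away from $\Gamma$. If both are terminal, they are on the same side because $\dC(T)\geq3$. If only $D'$ is terminal, it is still terminal for $F/D$, and (ii) applies. Suppose that neither is terminal. There are four cases.
\begin{itemize}
\item They are edge discs on opposite sides whose arcs share an endpoint. Then $F/D$ and $F/D'$ are equivalent.
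\item They are edge discs for the same segment. If the union of their arcs is essential, then $F/D$ and $F/D'$ have terminal discs on the same side. Otherwise the union bounds a disc in $F$. Each of $F/D$ and $F/D'$ is then equivalent to, or reduces to, the copy obtained by replacing that disc with a push-off of $D\cup D'$.
\item One boundary, say $\partial D$, bounds a disc in $F$ containing $D'\cap F$. Then $F/D'$ is equivalent to, or reduces to, $F/D$.
\item In the remaining case the two reductions commute.
\end{itemize}
In each case the claim follows from the inductive hypothesis.

Consider any representative $F'$ of the class of $F$. Call a component of its intersection with a triangle a \defn{defect} if it is an arc with both ends on one side, or a circle bounding no disc in $F'-\Gamma$. An innermost defect gives a reducing disc, after trivial circles are removed from its interior. If $F'$ has defects, all these discs have the same label, by the claim. Call that label the \defn{value} of $F'$. If $F'$ has no defects, removing its circles gives an equivalent normal copy with the same arcs, and the value of $F'$ is the label of that copy.

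If $D$ is a reducing disc for $F'$ and $D\cap F'$ misses $\Sigma-\Gamma$, then $\lambda(D)$ is the value of $F'$. When $F'$ has defects, this follows from the claim. When it has none, make it normal. The polygons are discs, so innermost circle and outermost arc surgeries make $D$ disjoint from $\Sigma-\Gamma$ without changing $D\cap F'$. Now $D$ starts a flow. By induction its end has label $\lambda(D)$, and by assumption this is the label of $F'$.

Any two representatives are joined by an isotopy with finitely many center and saddle tangencies in the interiors of triangles. The intersection patterns just before and just after a tangency can be made disjoint away from $\Gamma$, by pushing the triangle slightly to its two sides. By the previous paragraph, the value does not change if either pattern has a defect. Nor does it change if neither has one. So all representatives have the same value, which we define to be $\lambda(F)$. Finally, any reducing disc can be shrunk, by an equivalence, until its boundary misses $\Sigma-\Gamma$. This proves (i)--(iii).

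A generic isotopy between copies in $R$ changes the equivalence class only by crossing an edge or a vertex of $\Gamma$. Crossing an edge is a reduction along an edge disc, or the inverse of one. Up to edge crossings, crossing a vertex amounts to tubing the surface to a small sphere around the vertex, and this is the inverse of a reduction of the second kind. By (iii), $\lambda$ is constant.

However, both labels occur. If $R$ has a lower boundary surface, a push-off of it has label $\down$. If not, shrinking a lower compressing disc until it misses $\Gamma$ gives a copy with label $\down$. The same reasoning applies to $\up$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a flow in each region by Lemma \ref{flows}. Some of the flows run upward and some downward. Together with passages between parallel copies, they form a \defn{chain} passing through $F_1,\dots,F_m$. In the bridge case, the chain begins at a lower terminal disc and finishes at an upper one. Steps 1 and 2 concern the bridge case only.

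\smallskip
\noindent\emph{Step 1: some normal copy $F$ has $\rho(G(F))\geq n-1$.}
Suppose not. For each flow, Lemma \ref{graph} gives a compressing curve disjoint from the first graph, and from the arc $e$ if the flow starts with an edge disc. All later graphs of the flow lie in a neighborhood of these, so they also miss the curve.

Since $\dC(T)\geq3$, the compressing curves disjoint from a given large graph all belong to the same side. So every copy in the chain has a well-defined side, and this side is constant along each flow. By Lemma \ref{parallel}, parallel copies have the same side. But the side is lower at the beginning of the chain and upper at its finish, a contradiction.

\smallskip
\noindent\emph{Step 2: $n\leq18N+2$.}
Suppose that $n\geq18N+3$, and take $F$ as in Step 1. The edges of $G(F)$ fall into at most $3N$ families of parallel normal arcs. List the edges one family at a time, ordering each family by distance from its corner. Choose initial subgraphs $S\subset S'$ with
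\[ \rho(S)=6N+1,\qquad\rho(S')=18N+2. \]
Let $S_0$ be obtained from $S$ by deleting its first and last edge in each family, and define $S'_0$ from $S'$ in the same way. Each loses at most $6N$ edges. Let $\eta$ denote thin neighborhoods and $\eta'$ thicker ones, and put
\[ H_1=\eta(S_0),\qquad H_2=\eta'(S'_0)-\eta(S),\qquad H_3=F-\eta'(S'). \]
Then $\rho(H_1)\geq1$ and $\rho(H_3)\geq1$. The surface $\eta'(S')-\eta(S)$ has area $12N+1$. Up to discs and collars, $H_2$ is obtained from it by cutting along at most two arcs for each edge of $S'-S'_0$. Hence $\rho(H_2)\geq1$ as well.

Fix a side $U$ of $F$. Let $Z$ be the union of the rectangles in $U$ having both arcs in $S$, and define $Z'$ from $S'$ in the same way. An edge of $S_0$ has both of its parallel neighbors in $S$, one across a lower rectangle and one across an upper rectangle. Therefore
\[ S_0\subset Z\cap F\subset S,\qquad S'_0\subset Z'\cap F\subset S'. \]
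The frontiers of $\eta(Z)$ and $\eta'(Z')$ form a union $\mc A$ of disjoint annuli. They divide $U$ into the three parts $\eta(Z)$, $\eta'(Z')-\eta(Z)$, and $U-\eta'(Z')$, which contain $H_1$, $H_2$, and $H_3$ respectively. Choose an essential curve $c_i$ in a positive area component of $H_i$. By Lemma \ref{annuli}(2), some compressing curve for $U$ misses at least two of $c_1,c_2,c_3$.

The $c_i$ do not depend on $U$. So one of them misses both a curve of $\mc D_\down$ and a curve of $\mc D_\up$, contradicting $\dC(T)\geq3$.

\smallskip
\noindent\emph{Step 3: the chain can be followed in $O(N)$ steps.}
Call an ordered graph \defn{low}, or \defn{high}, if it has a mark within distance 5 of $\mc D_\down$, or of $\mc D_\up$. We construct a sequence of $O(N)$ steps in which every graph $Y$ satisfies:
\begin{equation}\label{good}
Y\text{ is large, and if }\rho(Y)<n-1\text{, then }Y\text{ is low or high.}
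\end{equation}
We will use the following observation. Suppose that a large graph $Y$ and the graph $G$ of some copy both lie in a set $Y^+$ with $\rho(Y^+)<n$. By Lemma \ref{graph}, a compressing curve misses $G$. This curve, an essential curve in $\eta(G)$, an essential frontier curve of $Y^+$, and a mark of $Y$ form a path of length at most 3. So $Y$ is low or high. In particular, \eqref{good} holds whenever $Y$ contains the graph of a copy.

By Lemma \ref{parallel}, a passage between parallel copies takes three steps. The intermediate graphs are large, have the same area as the graphs of the copies, and lie in them, so they satisfy \eqref{good}. Removing the circles after a collapse takes one step, since it only deletes components that lie in discs. The same is true of a reduction of the second kind.

Consider a collapse with edge disc bounded by $s\cup e$, bundle $Z$, and horizontal boundary $P$. Let $G$ and $G'$ be the graphs before and after it. Let $j$ be the number of sides of bad polygons that are segments of $Z$. Exactly $2j$ ends of edges of $G-P$ lie on $P$, however large $P$ may be.

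Suppose first that $\rho(P)=0$. Put $\delta=\eta(P\cup e)$, so that $\rho(\delta)\leq1$. The graphs $G$ and $G'$ agree outside $\delta$, they cross $\partial\delta$ at most $2j$ times, and $G'\cap\delta$ is a 1-manifold. We pass from $G$ to $G'$ through
\[ G\ \subset\ G\cup\partial\delta\ \supset\ (G-\delta)\cup\partial\delta\ \subset\ G'\cup\partial\delta\ \supset\ G'. \]
Each of these four changes takes $O(j+1)$ steps. For the second, delete the edges joining $P$ to $\partial\delta$ one at a time, delete $e$ if it is an edge, and then delete all of $P$ in one step. For the others, treat the $O(j)$ arcs one at a time and all isolated circles at once. Each vertex of valence two created here causes at most one extra deletion later, which does not affect the total count.

Every graph $Y$ in this passage contains $G$, contains $G'$, or lies between $(G-\delta)\cup\partial\delta$ and $G\cup\delta$. In the last case, each complementary region of $Y$ lies in $\delta$ or misses $G$. No such region carries $\pi_1T$, so $Y$ is large. Also $\rho(Y)\geq\rho(G\cup\delta)-1$, so the observation with $Y^+=G\cup\delta$ gives \eqref{good}.

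Suppose instead that $\rho(P)\geq1$. By Lemma \ref{bundle}(1), this happens only in the lowest or the highest region of the bridge case. We cut the flow short just before the first such collapse. Move each of the at most $2j$ edges that meet $P$, but are not in $P$, to the top of the order, by inserting a parallel edge there and deleting the original. Now $P$ is a union of components of an initial subgraph, so its essential frontier curves are marks. The flow in the lowest region runs downward and the flow in the highest region runs upward. By Lemma \ref{bundle}(2), the ordered graph is low in the first case and high in the second. If the flow in one of these regions is not cut short, its last graph misses the boundary of the terminal disc up to isotopy, and is likewise low or high.

All these changes of graph can be made in reverse, so we may follow the chain from its lower end to its upper end. If the lowest flow was cut short, we simply begin with an order of the kind just described. Each side of a bad polygon is removed by at most one collapse. The flows lie in different regions, so by \eqref{kneser} the sum of $j$ over all collapses is at most $3N$. Every collapse after the first in its flow has $j\geq1$, because its edge disc is a bad polygon. There are at most $4N+2$ flows. The total number of steps is therefore $O(N)$.

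\smallskip
\noindent\emph{Step 4: conclusion.}
In the bridge case, the sequence begins with a low graph and finishes with a high one. Take the last low graph, and the first high graph that does not precede it. By \eqref{good}, all graphs strictly between them have area at least $n-1\geq\lfloor n/2\rfloor$. Lemma \ref{marks} gives $\dC(T)=O(1+N/n)$. By Step 2, $n\,\dC(T)=O(n+N)=O(N)$.

In the fibered case, no graph is low or high, so every graph has area at least $n-1$. Follow the chain $k$ times in the infinite cyclic cover. In $O(kN)$ steps we pass from $G(F_1)$ to a subdivision of $\phi^{\pm k}(G(F_1))$. Only finitely many curves occur as marks of ordered subdivisions of $G(F_1)$. So for any essential curve $c$, Lemma \ref{marks} bounds $d(c,\phi^kc)$ by $O(kN/n)$ plus a term independent of $k$. Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apps2}]
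We use the theorem of J{\o}rgensen and Thurston, proved in detail in \cite{KR}. It provides a universal constant $c$ with the following property: every complete, orientable hyperbolic 3-manifold of finite volume $v$ has a compact connected submanifold that can be triangulated with at most $cv$ tetrahedra and whose complement consists of cusps and solid tori around short geodesics.

Let $\Sigma$ be the 2-skeleton of the second barycentric subdivision of this triangulation. It carries $\pi_1X$, and its pieces are balls, solid tori, and collars of boundary tori. So $\Sigma$ is a skeleton with $O(\vol(X))$ triangles. The inequality in the bridge case is trivial if $\dC(T)\leq2$, and Theorem \ref{main} gives everything else.
\end{proof}

\begin{proof}[Proof of Theorem \ref{apps1}]
For a bridge sphere, $n=2b(T)-2\geq b(T)$, so Corollary \ref{apps2} gives the inequality in (1). A hyperbolic link having a diagram with $t$ twist regions has volume at most $10v_3(t-1)$, where $v_3$ is the volume of the regular ideal tetrahedron \cite[Appendix]{La}. After enlarging $C$, this gives the rest of Conclusion (1).

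A Heegaard surface of a closed hyperbolic manifold has $g\geq2$, so $n=2g-2\geq g$. This gives Conclusion (2).

The mapping torus of a pseudo-Anosov map is hyperbolic, by Thurston's theorem. Conclusion (3) is therefore the fibered case of Corollary \ref{apps2}.
\end{proof}

\end{document}
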